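\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Curves with boundedly many crossings have the\\ mighty Erd\H os--Hajnal property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of curves in the plane is {\em $k$-intersecting} if any two of its members have at most $k$ points in common. Given a $k$-intersecting family of red curves and a $k$-intersecting family of blue curves, we show that one can keep a proportion $\delta(k)>0$ of each so that either {\em every} red curve meets every blue curve, or {\em no} red curve meets a blue curve. No bound is needed on the number of points shared by curves of different colors. If a positive proportion of the red--blue pairs are disjoint, then the second outcome can be guaranteed. These statements were proved by Fox, Pach, and Suk for pseudo-segments, that is, for $k=1$. As a corollary, every $k$-intersecting family splits into a bounded number of parts such that almost all pairs of parts are complete or empty.
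\end{abstract}

\section{Overview}

A {\em curve} is the image of an injective continuous map from $[0,1]$ to the plane. All families in this paper are finite, and any two curves that occur together are assumed to have finitely many common points. A family of curves is {\em $k$-intersecting} if any two of its members have at most $k$ common points, where $k\ge1$. The members of a $1$-intersecting family are called {\em pseudo-segments}. Two families $X,Y$ form a {\em complete pair} if each member of $X$ meets each member of $Y$, and an {\em empty pair} if no member of $X$ meets a member of $Y$. A pair of either kind is {\em homogeneous}.
\smallskip

In 2001, Pach and Solymosi~\cite{PaS01} proved two density theorems for a family of $n$ segments. If a positive proportion of the pairs cross, then there is a complete pair of subfamilies of size linear in $n$. If a positive proportion are disjoint, then there is an empty pair of linear size. Alon, Pach, Pinchasi, Radoi\v ci\'c, and Sharir~\cite{APPRS05} extended these results to semi-algebraic sets of bounded complexity. For arbitrary curves, there may be no homogeneous pair of linear size at all~\cite{Fo06,PaT06}. Tomon~\cite{To22} showed that for such curves, $3/4$ is the critical proportion of disjoint pairs beyond which a linear empty pair must appear.

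Families with boundedly many crossings lie between these extremes. Fox, Pach, and T\'oth~\cite{FPT11} proved that every $k$-intersecting family has a homogeneous pair of linear size, and they extended the first density theorem to such families. The second one, on disjoint pairs, was left open. More than a decade later, Fox, Pach, and Suk~\cite{FPS24} settled it for pseudo-segments. They showed that if $R\cup B$ is a family of pseudo-segments with $|R|=|B|$, then there is a homogeneous pair of linear size with one side in $R$ and the other in $B$. They call this the {\em mighty Erd\H os--Hajnal property}. To our knowledge, both this property and the density theorem for disjoint pairs have remained open for every $k\ge2$. We prove them for all $k$, under a weaker hypothesis.
\smallskip

A {\em $k$-pair} $(R,B)$ consists of a nonempty $k$-intersecting family $R$ of {\em red} curves and a nonempty $k$-intersecting family $B$ of {\em blue} curves. A red and a blue curve may have any finite number of common points.

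\begin{theorem}\label{main}
For every $k$ there is $\delta>0$ such that every $k$-pair $(R,B)$ has subfamilies $R'\subseteq R$ and $B'\subseteq B$, with $|R'|\ge\delta|R|$ and $|B'|\ge\delta|B|$, that form a homogeneous pair.
\end{theorem}

This is the case $\sigma=1/2$ of the following more precise result.

\begin{theorem}\label{density}
For every $k$ there are $c,t>0$ with the following property. Let $(R,B)$ be a $k$-pair and let $0<\sigma\le1$.
\begin{enumerate}
\item[(i)] If at least $\sigma|R||B|$ red--blue pairs are disjoint, then there is an empty pair $R'\subseteq R$, $B'\subseteq B$ with $|R'|\ge c\sigma^t|R|$ and $|B'|\ge c\sigma|B|$.
\item[(ii)] If at least $\sigma|R||B|$ red--blue pairs intersect, then there is a complete pair $R'\subseteq R$, $B'\subseteq B$ satisfying the same bounds.
\end{enumerate}
\end{theorem}

Splitting a single family into two halves at random, we see that (i) contains the missing density theorem for disjoint pairs. Part (ii) is a two-colored form of the theorem of Fox, Pach, and T\'oth. Since red--blue crossings are unrestricted, both parts go beyond \cite{FPT11,FPS24} even for $k=1$.

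As observed in~\cite{FPS24}, the mighty Erd\H os--Hajnal property leads to a strong form of the regularity lemma.

\begin{corollary}\label{regularity}
For every $k$ and $\varepsilon>0$ there is $M$ such that every $k$-intersecting family of at least $M$ curves can be partitioned into $M$ parts, whose sizes differ by at most one, so that all but at most $\varepsilon M^2$ ordered pairs of parts are homogeneous.
\end{corollary}

We do not try to optimize the constants. They must decay at least exponentially with $k$.

\begin{theorem}\label{example}
For every $k$ there is a $4k$-pair $(R,B)$ in which at least half of the red--blue pairs are disjoint, but every empty pair $R'\subseteq R$, $B'\subseteq B$ satisfies $|R'|\le2^{-k}|R|$ or $|B'|\le2^{-k}|B|$.
\end{theorem}

The proof of Theorem~\ref{example} adapts a construction of Pach, Reed, and Yuditsky~\cite{PRY18}, which realizes two cliques with an arbitrary bipartite graph between them by plane convex sets. Each clique is built around its own disk. All contacts between the two cliques take place in the narrow gap between the disks, into which each set sends out the tips that it needs. To prove Theorem~\ref{density}, we show that every $k$-pair with few intersecting red--blue pairs has large subfamilies of a similar shape, with two random samples in place of the disks. Because the crossings within each color are bounded, a typical curve has very few tips, and this is what allows us to pull the two colors apart. The reduction to this sparse case uses a standard tool, a form of which also appears in~\cite{PRY18}: in a graph that excludes a universal bipartite graph, the neighborhoods fall into boundedly many groups of similar ones.
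\medskip

Section~\ref{tools} states the earlier results that we need. In Section~\ref{construction}, we adapt the construction of~\cite{PRY18} to prove Theorem~\ref{example}. Section~\ref{structure} contains the main step, the sparse case of Theorem~\ref{density}(i). We deduce the general case in Section~\ref{strengthen}, and part (ii) in Section~\ref{complete}. Two routine lemmas and Corollary~\ref{regularity} are proved in the appendix.

\section{Faces, separators, and neighborhoods}\label{tools}

For two nonempty indexed families of sets $X$ and $Y$, let
$$\mu(X,Y)=\frac{|\{(x,y)\in X\times Y: x\cap y\ne\emptyset\}|}{|X||Y|}.$$
The diagonal pairs are included in $\mu(X,X)$. Logarithms are natural.

Curves are in {\em general position} if they are polygonal and each common point is a proper crossing of exactly two of them, interior to both.

\begin{lemma}\label{copies}
The members of any family of curves can be replaced by prescribed positive numbers of ``copies'', all in general position, so that copies of the same curve are disjoint, and copies of two curves with $j$ common points have between $j$ and $4j$ common points.
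\end{lemma}

Suppose that we take equally many copies of all red curves, and equally many copies of all blue curves. Then $\mu(R,B)$ is unchanged, and $\mu(R,R)$ and $\mu(B,B)$ do not increase. A complete or empty pair among the copies gives a pair of the same kind among the originals, containing at least the same proportion of each color. So, at the price of replacing $k$ by $4k$, we can always assume that a $k$-pair is in general position and that both families are as large as we wish.
\smallskip

Consider a family of curves in general position, with union $K$. The {\em vertices} of their arrangement are the crossings and the endpoints. Its {\em edges} are the open arcs into which the vertices cut the curves, and its {\em faces} are the components of $\mathbb R^2\setminus K$. An edge is either contained in the boundary of a given face or disjoint from it. By Euler's formula, the number of faces exceeds the number of crossings by at most one.

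Guibas, Sharir, and Sifrony~\cite{GSS89} proved that a single face in an arrangement of $m$ curves, any two of which meet at most $k$ times, has complexity $O(\lambda_{k+2}(m))$; see also~\cite[Chapter~5]{ShA95}. Here $\lambda_s(m)$ is the maximum length of a Davenport--Schinzel sequence of order $s$ on $m$ symbols, and $\lambda_s(m)=O_s(m\log^*m)$ by a theorem of Szemer\'edi~\cite{Sz74}. A weak form of these results is enough for us.

\begin{theorem}[\cite{GSS89,Sz74}]\label{face}
In the arrangement of a $k$-intersecting family of $m\ge2$ curves in general position, the boundary of each face contains $O_k(m\log m)$ vertices and edges.
\end{theorem}

A {\em string graph} is the intersection graph of a family of curves or, equivalently, of a family of path-connected sets in the plane. Lee~\cite{Le17} proved that every string graph with $m\ge1$ edges has a set of $O(\sqrt m)$ vertices whose removal leaves no component with more than two thirds of the vertices; see also~\cite{DRSW26}. Iterating this gives the following.

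\begin{lemma}\label{separator}
There is an absolute constant $c_0$ such that, for $1\le L\le n$, every string graph with at most $n$ vertices and at most $m$ edges has a set of at most $c_0L\sqrt m$ vertices whose removal leaves no component with more than $n/L$ vertices.
\end{lemma}

For a red curve $a$ of a $k$-pair $(R,B)$, let $N(a)$ be the set of blue curves that meet $a$. The next definition is a two-colored version of the one used in~\cite{AlBBM11,PRY18}.

\begin{definition}
The pair $(R,B)$ is {\em $U(d)$-free} if there is no $d$-element set $D\subseteq B$ such that every subset of $D$ has the form $N(a)\cap D$ with $a\in R$.
\end{definition}

In other words, the sets $N(a)$ have VC-dimension less than $d$. Haussler's packing lemma then reads as follows.

\begin{theorem}[\cite{Ha95}]\label{packing}
Let $(R,B)$ be $U(d)$-free and let $0<\gamma\le1$. Any collection of red curves whose neighborhoods pairwise differ in more than $\gamma|B|$ elements has $O_d(\gamma^{-d})$ members.
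\end{theorem}

Finally, for part (ii) of Theorem~\ref{density} we use a theorem of Fox and Pach.

\begin{theorem}[\cite{FoP12}]\label{poset}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If at least $\varepsilon n^2$ pairs in a family of $n$ curves intersect, then one can select a subcurve of each member so that the intersection graph of the subcurves has at least $\delta n^2$ edges and is the incomparability graph of a partial order.
\end{theorem}

\section{Few crossings vs.\ many crossings--Proof of Theorem~\ref{example}}\label{construction}

We flatten the picture of~\cite{PRY18}. The two disks become the upper and the lower half-plane, and the possible contact points become the points $1,\ldots,m$ of the $x$-axis.

For each nonempty $S\subseteq\{1,\ldots,m\}$, choose a different number $\lambda_S>0$. Let $a_S$ be the graph of the function $\lambda_S\cdot{\rm dist}(x,S)$ over $[0,m+1]$, and let $b_S$ be its mirror image in the $x$-axis. Then $a_S$ meets $b_T$ if and only if $S\cap T\neq\emptyset$.

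\begin{proof}[Proof of Theorem~\ref{example}]
Let $m=2k^2$, and let $R$ and $B$ consist of the curves $a_S$ and $b_S$, respectively, with $|S|=k$. Each of these curves has $2k-1$ breakpoints, and segments of two different curves of the same color have different slopes. Hence $(R,B)$ is a $4k$-pair. Two random $k$-element sets intersect with probability at most $k^2/m=1/2$.

In an empty pair, the union of the red index sets is disjoint from the union of the blue index sets. One of these unions has at most $k^2$ elements, so the corresponding side contains at most a proportion $\binom{k^2}{k}/\binom{2k^2}{k}\le2^{-k}$ of its color.
\end{proof}

The same picture shows that it is not enough to bound the crossings in one color. If the blue curves are disjoint vertical segments hanging from the points $1,\ldots,m$, then the curves $a_S$ have arbitrary nonempty neighborhoods. A random choice of $m$ such neighborhoods almost surely leaves no homogeneous pair of linear size.

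\section{The structure of a pair with few intersections}\label{structure}

The goal of this section is the following special case of Theorem~\ref{density}(i).

\begin{theorem}\label{sparse}
For every $k$ there are $\varepsilon,\delta>0$ such that every $k$-pair $(R,B)$ with $\mu(R,B)\le\varepsilon$ contains an empty pair $R'\subseteq R$, $B'\subseteq B$ with $|R'|\ge\delta|R|$ and $|B'|\ge\delta|B|$.
\end{theorem}

We treat the two colors one after the other. The next lemma confines the contacts of each red curve to a few connected sets, which rarely meet the corresponding sets of other curves. Since we shall apply it twice, the other family is allowed to consist of arbitrary connected sets. For a family $X$, we write $H(X)$ for the indexed family $(H(a))_{a\in X}$.

\begin{lemma}\label{caps}
For every $k$ there is $C\ge1$ such that the following holds for every integer $r\ge2$. Let $R$ be a $k$-intersecting family of at least $4r$ curves in general position. Let $Y$ be a nonempty family of connected sets, each containing a point that lies on no member of $R$. Suppose that $\mu(R,Y)\le1/(20r)$.

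Then there are $R'\subseteq R$ and $Y'\subseteq Y$, with $|R'|\ge|R|/4$ and $|Y'|\ge|Y|/(Cr^2)$, and a possibly empty set $H(a)\subseteq\mathbb R^2$ for each $a\in R'$, such that
\begin{enumerate}
\item[(a)] $H(a)$ has at most $C\log r$ path components, called the {\em caps} of $a$, and each of them meets $a$;
\item[(b)] $a\cap y\subseteq H(a)$ for all $a\in R'$ and $y\in Y'$;
\item[(c)] $\mu(H(R'),H(R'))\le (C\log r)/r$;
\item[(d)] $\mu(H(R'),Y')\le (C\log r)/r$.
\end{enumerate}
\end{lemma}

We first describe the sets $H(a)$. Fix a point $p$ that lies on no member of $R$. Let $K$ be the union of some members of $R$, and let $a,a'$ be two other members. Denote by $F$, $F(a)$, and $F(a,a')$ the faces containing $p$ in the arrangements formed by $K$, $K\cup a$, and $K\cup a\cup a'$, respectively. Put
$$H(a)=F\setminus F(a).$$
Thus $H(a)$ is the part of $F$ that $a$ covers or cuts off from $p$.

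A {\em tip} of $a$ with respect to $K$ is a component of $a\setminus K$ that lies on the boundary of $F(a)$. Let $t(a,K)$ be the number of tips. They correspond to the edges of $F(a)$ that belong to $a$, and their union is $F\cap\partial F(a)$. A tip of $a$ is {\em spoiled} by $a'$ unless it is disjoint from $a'$ and lies on $\partial F(a,a')$. Let $s(a,a')$ be the number of tips of $a$ spoiled by $a'$, and let $v(a,a')$ be the number of points of $a\cap a'$ on $\partial F(a,a')$.

\begin{claim}\label{topology}
With this notation, the following statements hold.
\begin{enumerate}
\item[(1)] Every path component of $H(a)$ contains a tip of $a$.
\item[(2)] If $s(a,a')=s(a',a)=0$, then $H(a)\cap H(a')=\emptyset$.
\item[(3)] $s(a,a')\le t(a,K)-t(a,K\cup a')+2v(a,a')$.
\end{enumerate}
\end{claim}

\begin{proof}
(1) Let $x\in H(a)$. Follow a path in $F$ from $x$ to $p$ until it first reaches the closure of $F(a)$. This initial part lies in $H(a)$ and ends on a tip. The tip itself is a path-connected subset of $H(a)$.

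(2) A tip of $a$ that is not spoiled by $a'$ lies in the closure of $F(a')$ and avoids $K\cup a'$. It is therefore contained in $F(a')$. Similarly, all tips of $a'$ are contained in $F(a)$. Consider the nonempty open set $W=F(a)\cup F(a')\subseteq F$. A boundary point of $W$ inside $F$ would lie on a tip of $a$ or of $a'$, and so it would belong to $W$, which is impossible. As $F$ is connected, $W=F$. This means that $H(a)\cap H(a')=\emptyset$.

(3) Take a tip of $a$ with respect to $K\cup a'$. If it has an endpoint in $a\cap a'$, then this endpoint lies on $\partial F(a,a')$, and there are at most $2v(a,a')$ such tips. Otherwise, it is a whole component of $a\setminus K$, disjoint from $a'$ and lying on $\partial F(a,a')$. Since $F(a,a')\subseteq F(a)$, it is then a tip with respect to $K$ that is not spoiled by $a'$. Hence $t(a,K\cup a')\le t(a,K)-s(a,a')+2v(a,a')$.
\end{proof}

We now choose $K$ at random, and estimate expectations by symmetry, in the manner of Clarkson and Shor~\cite{ClS89}. We also randomize the size of the sample, so that the difference in (3) telescopes.

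\begin{proof}[Proof of Lemma~\ref{caps}]
All implicit constants depend only on $k$. In each member of $Y$, fix a point that lies on no member of $R$. Make three independent uniform choices: an ordering $a_1,a_2,\ldots$ of $R$, a set $y_0\in Y$, and an index $J\in\{r,\ldots,2r-1\}$. Let $p$ be the point fixed in $y_0$. For $j\le2r+1$, let $K_j=a_1\cup\dots\cup a_j$, let $F_j$ be the face of $K_j$ containing $p$, and let $Y_j$ be the family of members of $Y$ contained in $F_j$. We use the above notation with $K=K_J$, and put $R^*=R\setminus\{a_1,\ldots,a_J\}$. Note that $|R^*|\ge|R|/2$.
\smallskip

{\em The size of $Y_J$.} Let $\theta=1/(20kr^2)$. The probability that $y_0$ meets $K_J$ is at most $2r\mu(R,Y)\le1/10$. If it does not, then $y_0\subseteq F_J$, because $y_0$ is connected. The arrangement $K_J$ has at most $2kr^2$ faces. Hence at most $|Y|/10$ members of $Y$ lie in faces that contain fewer than $\theta|Y|$ members. So the event
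$$E:\qquad |Y_J|\ge\theta|Y|$$
has probability at least $4/5$.
\smallskip

{\em The number of tips.} For $r\le j\le2r$, put $t_j=\mathbb E\,t(a_{j+1},K_j)$. This is the expected number of edges of $F_{j+1}$ that belong to $a_{j+1}$. The face $F_{j+1}$ does not depend on the order of the first $j+1$ curves, so Theorem~\ref{face} gives $t_j=O(\log r)$. Thus, if $T$ denotes the average of $t(a,K_J)$ over $a\in R^*$, then
\begin{equation}\label{eqT}
\mathbb E\,T=O(\log r).
\end{equation}

{\em The number of spoiled tips.} For $r\le j<2r$, the same symmetry shows that the expected number of points of $a_{j+1}\cap a_{j+2}$ on $\partial F_{j+2}$ is $O(j\log j)/\binom{j+2}{2}=O((\log r)/r)$. Let $S$ be the average of $s(a,a')$ over the ordered pairs of distinct curves in $R^*$. We apply Claim~\ref{topology}(3) with $K=K_j$, $a'=a_{j+1}$, and $a=a_{j+2}$, and obtain
\begin{equation}\label{eqS}
\mathbb E\,S\le\frac1r\sum_{j=r}^{2r-1}(t_j-t_{j+1})+O\Big(\frac{\log r}r\Big)\le\frac{t_r}r+O\Big(\frac{\log r}r\Big)=O\Big(\frac{\log r}r\Big).
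\end{equation}

{\em The sets that meet a cap.} Let $Z=\mu(H(R^*),Y_J)$ if $E$ holds, and let $Z=0$ otherwise. A member of $Y_J$ meets $H(a_{J+1})$ if and only if it does not belong to $Y_{J+1}$. Therefore,
$$\mathbb E\,Z=\frac1r\;\mathbb E\sum_j\Big(1-\frac{|Y_{j+1}|}{|Y_j|}\Big),$$
where the sum runs over those $j\in\{r,\ldots,2r-1\}$ for which $|Y_j|\ge\theta|Y|$. Since $|Y_j|$ is nonincreasing, these indices form an initial interval. The last term is at most $1$. Every other term is at most $\log(|Y_j|/|Y_{j+1}|)$, and these logarithms add up to at most $\log(1/\theta)$. Hence
\begin{equation}\label{eqZ}
\mathbb E\,Z\le\frac{1+\log(1/\theta)}r=O\Big(\frac{\log r}r\Big).
\end{equation}

By Markov's inequality, with probability at least $1/2$ the event $E$ holds and each of $T,S,Z$ is at most ten times its expectation. Fix such an outcome. Let $Y'=Y_J$, and let $R'$ consist of the curves in $R^*$ with at most $2T$ tips. Then $|R'|\ge|R^*|/2\ge|R|/4\ge r$.

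Property (a) follows from \eqref{eqT} and Claim~\ref{topology}(1). Property (b) holds because $y\subseteq F_J$, and $a$ is disjoint from $F(a)$. By Claim~\ref{topology}(2), we have $\mu(H(R'),H(R'))\le8S+1/|R'|$, so \eqref{eqS} gives (c). Finally, $\mu(H(R'),Y')\le2Z$, so \eqref{eqZ} gives (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
By Lemma~\ref{copies}, we may assume that $(R,B)$ is in general position and that both families are large. Let $C$ be the constant of Lemma~\ref{caps}. Choose an integer $r$ that is sufficiently large in terms of $C$, and put
$$\varepsilon=\frac1{20r^6},\qquad \beta=\lceil6C\log r\rceil,\qquad\zeta=\frac{C\log r}r.$$

Apply Lemma~\ref{caps} to $R$ and $B$, with $r^6$ in place of $r$. We get $R_1\subseteq R$, $B_1\subseteq B$, and sets $H(a)$ for $a\in R_1$. By (a), the set $\hat a=a\cup H(a)$ is connected. It contains a point that lies on no blue curve. By (b), a curve of $B_1$ meets $\hat a$ only if it meets $H(a)$. Thus (d) gives
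$$\mu\big(B_1,(\hat a)_{a\in R_1}\big)\le\frac{6C\log r}{r^6}\le\frac1{20r}.$$
So we can apply Lemma~\ref{caps} again, with parameter $r$, to the $k$-intersecting family $B_1$ and the connected sets $\hat a$. We get $B_2\subseteq B_1$, $R_2\subseteq R_1$, and sets $H(b)$ for $b\in B_2$. We have
$$|R_2|\ge\frac{|R|}{4Cr^2},\qquad|B_2|\ge\frac{|B|}{4Cr^{12}}.$$
Every curve of $R_2\cup B_2$ has at most $\beta$ caps, and the two applications of (b) give
\begin{equation}\label{contacts}
a\cap b\subseteq H(a)\cap H(b)\qquad\mbox{for all }a\in R_2,\ b\in B_2.
\end{equation}
The second application shows that $\mu(H(B_2),H(B_2))$ and $\mu(H(R_2),H(B_2))$ are at most $\zeta$. The first one shows that
$$\mu(H(R_2),H(R_2))\le(Cr^2)^2\cdot\frac{6C\log r}{r^6}\le\zeta.$$

From now on, only the caps matter. Repeat all members of $R_2$ equally often, and likewise for $B_2$, so that both families have the same size $n\ge4\beta$. Each repeated member keeps its caps, and none of the three densities changes. The intersection graph of all the caps is a string graph with at most $2\beta n$ vertices and at most $3\beta^2\zeta n^2$ edges. Apply Lemma~\ref{separator} with $L=8\beta^2$. Since $\beta^3\sqrt\zeta\to0$ as $r\to\infty$, it removes at most
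$$8c_0\beta^3\sqrt{3\zeta}\,n\le n/2$$
caps. The remaining caps form components, which we call {\em clusters}, each with at most $n/(4\beta)$ caps.

Call a curve {\em intact} if none of its caps was removed. Each color has at least $n/2$ intact curves. An intact red curve shares a cluster with at most $\beta\cdot n/(4\beta)=n/4$ blue curves. Hence at least $n^2/8$ red--blue pairs of intact curves share no cluster.

Color the clusters red or blue, independently and uniformly at random. Let $R'$ and $B'$ consist of the intact red and blue curves, respectively, all of whose caps lie in clusters of their own color. By \eqref{contacts}, $(R',B')$ is an empty pair. Each of the pairs counted above belongs to $R'\times B'$ with probability at least $4^{-\beta}$. So for some coloring, $|R'||B'|\ge4^{-\beta}n^2/8$, and both $|R'|$ and $|B'|$ are at least $4^{-\beta}n/8$. Discarding the repetitions, we obtain the theorem with $\delta=4^{-\beta}/(32Cr^{12})$.
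\end{proof}

\section{Strengthening Theorem~\ref{sparse}}\label{strengthen}

Theorem~\ref{sparse} forbids a fixed bipartite pattern, and this forces the neighborhoods to fall into few groups. Such groupings appear in~\cite{AlBBM11,PRY18}, and their use for finding nearly homogeneous pairs is standard; see, for example,~\cite{LoS10}.

\begin{lemma}\label{groups}
For every $k$ there are $d$ and $A$ with the following property. For every $k$-pair $(R,B)$ and every $0<\gamma\le1$, the family $R$ can be partitioned into at most $A\gamma^{-d}$ classes so that $|N(a)\bigtriangleup N(a')|\le\gamma|B|$ whenever $a$ and $a'$ belong to the same class.
\end{lemma}

\begin{proof}
Take $\varepsilon<1$ and $\delta$ from Theorem~\ref{sparse}. Consider a random bipartite graph with $d$ red and $d$ blue vertices and edge probability $\varepsilon/2$. The probability that it has an empty pair with both sides of size at least $\delta d$ is at most $4^d(1-\varepsilon/2)^{\delta^2d^2}$. Hence, for large $d$, some outcome has no such pair, has at most $\varepsilon d^2$ edges, and has $d$ distinct red neighborhoods. By Theorem~\ref{sparse}, this graph is not the red--blue intersection graph of a $k$-pair. It follows that every $k$-pair is $U(d)$-free.

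Choose a maximal set of red curves whose neighborhoods pairwise differ in more than $\gamma|B|/2$ elements. By Theorem~\ref{packing}, it has $O_d(\gamma^{-d})$ members. Assign each red curve to a chosen curve whose neighborhood differs from its own in at most $\gamma|B|/2$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}(i)]
At least $\sigma|R|/2$ red curves each avoid at least $\sigma|B|/2$ blue curves. Apply Lemma~\ref{groups} to these red curves with $\gamma=\varepsilon\sigma/2$, where $\varepsilon<1$ is the constant of Theorem~\ref{sparse}. The largest class $R_1$ has $\Omega_k(\sigma^{d+1}|R|)$ members. Fix $a_0\in R_1$, and put $B_1=B\setminus N(a_0)$. Then $|B_1|\ge\sigma|B|/2$, and every curve of $R_1$ meets at most $\gamma|B|\le\varepsilon|B_1|$ curves of $B_1$. Theorem~\ref{sparse}, applied to $(R_1,B_1)$, gives the required empty pair.
\end{proof}

\section{Completing the proof of Theorem~\ref{density}}\label{complete}

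It remains to find complete pairs. We first shorten the curves so that few pairs of the same color intersect.

\begin{lemma}\label{shorten}
For every $k$ and $\eta>0$ there is $\rho=\rho(k,\eta)>0$ with the following property. Let $(R,B)$ be a $k$-pair in general position with $\mu(R,B)\ge1/2$, and suppose that $|R|$ and $|B|$ are sufficiently large in terms of $k$ and $\eta$. Then there are a family $\tilde R$ of subcurves of distinct members of $R$ and a subfamily $\tilde B\subseteq B$, together in general position, such that
$$|\tilde R|\ge\rho|R|,\qquad|\tilde B|\ge\rho|B|,\qquad\mu(\tilde R,\tilde R)\le\eta,\qquad\mu(\tilde R,\tilde B)\ge1/2.$$
\end{lemma}

\begin{proof}
Let $\ell=\lceil2k/\eta\rceil$. At least $|R|/4$ red curves each meet at least $|B|/4$ blue curves. On each such curve $a$, mark one crossing with every blue curve that it meets. Choose disjoint subcurves $a^1,\ldots,a^\ell$ of $a$, not ending at crossings, each containing at least $|B|/(8\ell)$ marks.

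For each $i\le\ell$, the curves $a^i$ and the family $B$ form a $k$-pair. Apply Lemma~\ref{groups} to each of these pairs with $\gamma=1/(16\ell)$, and let $R_1$ be the largest class in the common refinement of the $\ell$ partitions. Then $|R_1|\ge|R|/(4(A\gamma^{-d})^\ell)$.

For distinct $a,a'\in R_1$, the subcurves $a^i$ and $(a')^i$ meet for at most $k$ values of $i$. Hence there is an $i$ for which $\tilde R=\{a^i:a\in R_1\}$ satisfies
$$\mu(\tilde R,\tilde R)\le k/\ell+1/|R_1|\le\eta.$$
Let $\tilde B$ be the neighborhood of one member of $\tilde R$. Then $|\tilde B|\ge|B|/(8\ell)$, and every member of $\tilde R$ misses at most $\gamma|B|\le|\tilde B|/2$ curves of $\tilde B$.
\end{proof}

Once both colors are sparse, the number of crossings plays no further role. The proof of the next claim ends with an argument on partial orders in the spirit of~\cite{FPT10}.

\begin{claim}\label{chains}
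There are absolute constants $\eta,\kappa>0$ such that any two families of curves $R,B$ with $\mu(R,R)\le\eta$, $\mu(B,B)\le\eta$, and $\mu(R,B)\ge1/2$ contain a complete pair $R'\subseteq R$, $B'\subseteq B$ with $|R'|\ge\kappa|R|$ and $|B'|\ge\kappa|B|$.
\end{claim}

\begin{proof}
Let $\delta_0\le1$ be the constant given by Theorem~\ref{poset} for $\varepsilon=1/8$. Put $\eta=\delta_0^9/12$ and $\kappa=\delta_0^9/72$. By Lemma~\ref{copies}, we may assume that $|R|=|B|=n$.

At least $(2n)^2/8$ pairs in $R\cup B$ intersect. So Theorem~\ref{poset} gives a partial order $\prec$ on $R\cup B$ with at least $4\delta_0n^2$ incomparable pairs, in which any two incomparable curves intersect. At most $\eta n^2$ of these pairs are monochromatic, so at least $\delta_0n^2$ are red--blue.

Choose $a_1,a_2,a_3\in R$ and $b_1,b_2,b_3\in B$ independently and uniformly. By two applications of Jensen's inequality, with probability at least $\delta_0^9$ every $a_i$ is incomparable with every $b_j$. The probability that two of the $a_i$, or two of the $b_j$, are equal or incomparable is at most $6\eta=\delta_0^9/2$. By symmetry, with probability at least $\delta_0^9/72=\kappa$, all nine red--blue pairs are incomparable, $a_1\prec a_2\prec a_3$, and $b_1\prec b_2\prec b_3$.

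Thus we can fix $a_1,a_3,b_1,b_3$, with each of the two red curves incomparable with each of the two blue ones, so that
$$R'=\{a\in R:a_1\prec a\prec a_3\}\quad\mbox{and}\quad B'=\{b\in B:b_1\prec b\prec b_3\}$$
satisfy $|R'||B'|\ge\kappa n^2$. Let $a\in R'$ and $b\in B'$. If $a\prec b$, then $a_1\prec b_3$, and if $b\prec a$, then $b_1\prec a_3$. Both are impossible, so $a$ and $b$ are incomparable and therefore intersect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}(ii)]
At least $\sigma|R|/2$ red curves each meet at least $\sigma|B|/2$ blue curves. Apply Lemma~\ref{groups} to them with $\gamma=\sigma/4$. Let $R_1$ be the largest class, and let $B_1$ be the neighborhood of one of its members. Then
$$|R_1|=\Omega_k(\sigma^{d+1}|R|),\qquad|B_1|\ge\sigma|B|/2,\qquad\mu(R_1,B_1)\ge1/2.$$
It suffices to find a complete pair containing a proportion $\Omega_k(1)$ of both $R_1$ and $B_1$. By Lemma~\ref{copies}, we may assume that these families are large and in general position.

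Take $\eta$ from Claim~\ref{chains}, and let $\rho=\rho(k,\eta)$. First shorten the red curves, using Lemma~\ref{shorten} with $\eta\rho^2$ in place of $\eta$. Then apply the lemma to the resulting pair with the colors exchanged and with parameter $\eta$. The second step retains at least a proportion $\rho$ of the red subcurves, so it multiplies their density by at most $\rho^{-2}$. The final pair therefore satisfies the hypotheses of Claim~\ref{chains}. The curves that contain the members of the complete pair given by the claim also form a complete pair, and they make up a proportion $\Omega_k(1)$ of each family.
\end{proof}

This completes the proof of Theorem~\ref{density}, and hence of Theorem~\ref{main}.

\appendix
\section{The Appendix}

\subsection{The Proof of Lemma~\ref{copies}}

\begin{proof}
The union of the curves is a finite plane graph, whose vertices are the endpoints and the common points. Redraw it with polygonal edges, so that no two edges are collinear at a vertex.

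Take a small disk around each common point. Every curve through this point meets the disk in one or two radii. Replace this part of the curve by a segment that starts at one of its boundary points and ends slightly beyond the center. If the curve has a second boundary point, add a segment leading to it. After a small generic perturbation, any two of these paths cross at least once and at most four times, and all curves are in general position. Finally, replace each curve by the prescribed number of disjoint parallel curves, running sufficiently close to it.
\end{proof}

\subsection{The Proof of Lemma~\ref{separator}}

\begin{proof}
In each round, apply Lee's theorem to every component with more than $n/L$ vertices. There are fewer than $L$ such components, and together they have at most $m$ edges. By the Cauchy--Schwarz inequality, a round removes $O(\sqrt{Lm})$ vertices. The process stops after at most $1+\log_{3/2}L=O(\sqrt L)$ rounds.
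\end{proof}

\subsection{The Proof of Corollary~\ref{regularity}}

\begin{proof}
Let $X$ be the family, and let $n=|X|$. By Lemma~\ref{copies}, we can take a red and a blue copy of each curve so that the copies form a $4k$-pair. Let $\delta<1$ be the corresponding constant in Theorem~\ref{main}. Identify $X\times X$ with the set of red--blue pairs, and call a product of two subfamilies a {\em rectangle}.

Initially, $X\times X$ is the only {\em unfinished} rectangle. In each round, use Theorem~\ref{main} to split every unfinished rectangle into a homogeneous one, containing at least a proportion $\delta^2$ of its pairs, and at most two new unfinished ones. Stop after $j$ rounds, where $(1-\delta^2)^j\le\varepsilon/16$. We obtain a partition of $X\times X$ into at most $2^{j+1}$ rectangles, and the unfinished ones contain at most $\varepsilon n^2/16$ pairs. The sides of all these rectangles divide $X$ into at most $Q=2^{2^{j+2}}$ atoms.

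Let $M=\lceil4Q/\varepsilon\rceil$. List the curves atom by atom, and cut the list into $M$ consecutive parts whose sizes differ by at most one. At most $Q$ parts are not contained in an atom, and they occur in at most $2QM\le\varepsilon M^2/2$ ordered pairs. There are $M\le\varepsilon M^2/4$ diagonal pairs. Every other pair of parts lies in a single rectangle, and it is homogeneous unless this rectangle is unfinished. Each part has at least $n/(2M)$ members, so the last case occurs for at most $\varepsilon M^2/4$ pairs.
\end{proof}

\end{document}
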